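\documentclass[12pt]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Multiplicative Hankel matrices and Fourier type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fourier matrix of a finite field is studied as a multiplicative Hankel matrix. The Mellin transform turns it into multiplication by Gauss sums, and by iterating this fact it is shown that every contractive matrix is a limit of compressions of Fourier matrices to systems of disjointly supported vectors. It follows that an operator between Banach spaces has Fourier type $2$ if and only if it factors through a Hilbert space. This solves the problem of extending Kwapie\'n's theorem to operators. The result holds for every infinite locally compact abelian group, with equality of the two norms. For $1<p<2$, however, Fourier type $p$ is shown to depend on the group, even for spaces. In particular, neither of the properties Fourier type $p$ and Walsh type $p$ implies the other.
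\end{abstract}

\maketitle

\section{Introduction}
The Fourier matrix of the finite field $\F_q$ is
\[ F_q:=\left(\frac{\psi(xy)}{\sqrt q}\right)_{x,y\in\F_q}, \]
where $\psi$ is the standard additive character. One usually thinks of it as the character table of an additive group. Its entries are functions of the product $xy$, so it is also a finite analogue of Helson's multiplicative Hankel matrices. Brevig, Perfekt, Seip, Siskakis, and Vukoti\'c \cite{BPSSV} found the spectrum of the basic infinite matrix of this kind, $((\sqrt{mn}\log (mn))^{-1})_{m,n\ge2}$. They realized it as an integral operator and applied the Mellin transform, which converts the main part of that operator into multiplication by $\Gamma(z)\Gamma(1-z)$. The necessary information is then read off from the multiplier.

We will use a similar multiplier formula for $F_q$ in order to solve a problem about Banach spaces. Let $G$ be a locally compact abelian group, equip its dual $\widehat G$ with the Plancherel measure, and put $\widehat f(\xi)=\int_G f(x)\xi(x)\,dx$. Let $1<p\le2$ and $p'=p/(p-1)$. A bounded operator $T\colon X\to Y$ has \emph{Fourier type $p$ with respect to $G$} if
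\[ \|T\widehat f\|_{L^{p'}(\widehat G;Y)}\le C\|f\|_{L^p(G;X)},\qquad f\in (L^1(G)\cap L^2(G))\otimes X. \]
We call the best constant $C_p(T,G)$, or $C_p(X,G)$ when $T$ is the identity on $X$. The notion is due to Peetre \cite{Pe} for $G=\R$ and to Milman \cite{Mi} for general groups. The groups $\R$, $\T$, and $\Z$ give the same property (see \cite{Ko,PW}), called simply Fourier type $p$. The Cantor group $\Z_2^\infty$ gives what is called Walsh type $p$.

Kwapie\'n \cite{Kw} proved in 1972 that a space has Fourier type $2$ if and only if it is isomorphic to a Hilbert space. His argument uses the hypothesis twice, once to get type $2$ and once to get cotype $2$. For operators it therefore shows only that a \emph{product of two} operators of Fourier type $2$ factors through a Hilbert space. Whether a single such operator does so is a long-standing problem, for which we refer to the monograph of Pietsch and Wenzel \cite{PW} and to Hinrichs \cite{Hi}.

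Let $\gamma_2(T)$ be the infimum of $\|T_1\|\|T_2\|$ over all factorizations $T=T_1T_2$ through a Hilbert space, with $\gamma_2(T)=\infty$ if there is none. We solve the problem in the following sharp form.

\begin{theorem}\label{main}
For every infinite locally compact abelian group $G$ and every bounded operator $T$ between complex Banach spaces,
\[ C_2(T,G)=\gamma_2(T). \]
\end{theorem}

The closest earlier results that we know of are these. Hinrichs \cite{Hi} showed that the natural finite-dimensional gradations of the two norms are not uniformly equivalent, so a unitary matrix cannot in general be controlled by the Fourier matrix of the same size. Hinrichs and Pi\~neyro \cite{HP} showed that Fourier type $2$ implies Fourier type $2$ with respect to every locally compact abelian group. Theorem~\ref{main} contains their theorem and also its converse for infinite groups.

The proof is based on a property of the scalar matrices $F_q$, established in Section~\ref{mellin}. The Mellin transform on $\F_q$ is the expansion in multiplicative characters, and Gauss sums take the place of the Gamma function. By a theorem of Katz \cite{Ka}, the Gauss sums along a coset of characters can be prescribed almost at will. One large Fourier matrix can therefore imitate a product of two smaller ones with an arbitrary diagonal unitary matrix between them. Repeating this doubles the length of the product each time, and in the end we reach every unitary matrix. Theorem~\ref{main} is deduced in Section~\ref{factor}.

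We then ask whether the choice of group is also immaterial when $p<2$. This is another old question, already for the pair of Fourier type and Walsh type; see \cite{GKKT,PW} for background. Bourgain \cite{B1,B2} showed that for each of $\T$ and $\Z_2^\infty$, the spaces with Fourier type $p$ for \emph{some} $p>1$ are the $B$-convex spaces. For a fixed exponent we find that there is no implication at all. Let $\mathcal G$ consist of $\T$ and the compact groups $\Z_\ell^\infty$ with $\ell$ prime.

\begin{theorem}\label{indep}
Let $1<p<2$, and let $\mathcal S$ be any subset of $\mathcal G$. There is a separable reflexive Banach space which has Fourier type $p$ with respect to every group in $\mathcal S$ and with respect to no other group in $\mathcal G$.
\end{theorem}

The reason for the difference is that, when $p<2$, a function with a large Fourier transform has additive structure. Section~\ref{doubling} turns this into an estimate on products of two groups, and the spaces are constructed in Section~\ref{failure}. Section~\ref{exponent} records a question that we leave open.

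All Banach spaces below are complex. We write $\Z_m=\Z/m\Z$, we let $|A|$ be the cardinality of a set $A$, and $\delta_x$ is the indicator function of the point $x$. On a finite set, $\|\cdot\|_p$ refers to counting measure.

\section{Compressions of the matrix $F_q$}\label{mellin}
Call a matrix $J$ a \emph{disjoint isometry} if its columns are unit vectors with pairwise disjoint supports. A \emph{disjoint compression} of a matrix $B$ is a matrix $J_2^*BJ_1$, where $J_1$ and $J_2$ are disjoint isometries. For a family $\mathcal B$ of matrices, we write $A\prec\mathcal B$ if $A$ is a limit of disjoint compressions of members of $\mathcal B$. A product of disjoint isometries is a disjoint isometry. Hence the relation is transitive: if $A\prec \mathcal B$, and $B\prec\mathcal C$ for all $B$ in $\mathcal B$, then $A\prec\mathcal C$.

\begin{theorem}\label{compress}
Let $U$ be a finite square matrix with $\|U\|\le1$, and let $\ell$ be a prime. Then
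\[ U\prec\{F_q: q \text{ prime}\}\qquad\text{and}\qquad U\prec\{F_{\ell^k}:k\ge1\}. \]
\end{theorem}

For $m\geq2$, let $E_m=(m^{-1/2}e^{2\pi i jk/m})_{j,k\in\Z_m}$. Thus $E_m^4=I$, and $E_q=F_q$ when $q$ is prime. We extend the multiplicative characters of $\F_q$ by setting $\chi(0)=0$. If $\chi$ is nontrivial, then the normalized Gauss sum $\tau(\chi)=q^{-1/2}\sum_x\chi(x)\psi(x)$ has modulus one, and a change of variables gives
\begin{equation}\label{gauss}
F_q\chi=\tau(\chi)\overline{\chi}.
\end{equation}

Suppose that $q\equiv1 \pmod m$. Fix a multiplicative character $\eta$ of order $m$, and define $\kappa\colon\F_q^*\to\Z_m$ by $\eta(x)=e^{2\pi i\kappa(x)/m}$. For a multiplicative character $\chi$ and a function $v$ on $\Z_m$, set
\[ J_\chi v(x):=\sqrt{\frac{m}{q-1}}\,\chi(x)v(\kappa(x))\quad (x\neq0),\qquad J_\chi v(0):=0. \]
Each fiber of $\kappa$ has $(q-1)/m$ points, so $J_\chi$ is a disjoint isometry.

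\begin{lemma}\label{intertwine}
Suppose that $\chi$ is not a power of $\eta$, and let $\Delta_\chi$ be the diagonal unitary matrix with entries $\tau(\chi\eta^{-k})$, $k\in\Z_m$. Then
\[ F_qJ_\chi=J_{\overline\chi}\,E_m\Delta_\chi E_m. \]
\end{lemma}

\begin{proof}
Put $e_j(k)=e^{2\pi ijk/m}$. Since $E_me_j=\sqrt m\,\delta_{-j}$ and $\sqrt m\,E_m\delta_{-j}=e_{-j}$, we have $E_m\Delta_\chi E_me_j=\tau(\chi\eta^j)e_{-j}$. Up to the same constant factor, $J_\chi e_j$ is $\chi\eta^j$ and $J_{\overline\chi}e_{-j}$ is its complex conjugate. By \eqref{gauss}, the two sides agree on each $e_j$.
\end{proof}

The information that we need about the multiplier is a special case of Katz's theorem on the joint distribution of Gauss sums \cite[Chapter~9]{Ka}.

\begin{lemma}[Katz]\label{katz}
Fix $m\ge2$. As $q\to\infty$ through prime powers congruent to $1$ modulo $m$, the points
\[ \big(\tau(\chi),\tau(\chi\eta),\ldots,\tau(\chi\eta^{m-1})\big), \]
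where $\chi$ runs over the characters that are not powers of $\eta$, become equidistributed in $\T^m$.
\end{lemma}

In particular, given $\varepsilon>0$, every diagonal unitary $m\times m$ matrix is within $\varepsilon$ of some $\Delta_\chi$ once $q$ is large enough.

For a unitary matrix $F$, let $W_k(F)$ be the set of all products
\[ FD_1FD_2\cdots D_{k-1}F \]
with $k$ factors $F$ and diagonal unitary matrices $D_i$. Thus $W_1(F)=\{F\}$. The next lemma halves the length of such a product at the cost of enlarging the matrices.

\begin{lemma}\label{halve}
Let $Q$ be an infinite set of prime powers congruent to $1$ modulo $m$. If $A$ is in $W_{2k}(E_m)$, then $A\prec\bigcup_{q\in Q}W_k(F_q)$.
\end{lemma}

\begin{proof}
Group the factors in pairs to write
\[ A=(E_m\Delta_1E_m)D_1(E_m\Delta_2E_m)D_2\cdots D_{k-1}(E_m\Delta_kE_m), \]
where all $\Delta_i$ and $D_i$ are diagonal and unitary. Given $\varepsilon>0$, Lemma~\ref{katz} provides $q$ in $Q$ and characters $\chi_1,\ldots,\chi_k$ of $\F_q^*$, none a power of $\eta$, such that $\|\Delta_i-\Delta_{\chi_i}\|<\varepsilon$. Let $A'$ be the product obtained by replacing each $\Delta_i$ by $\Delta_{\chi_i}$. Then $\|A-A'\|\le k\varepsilon$.

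Regard $D_i$ as a function on $\Z_m$. Let $\widetilde D_i$ be the diagonal unitary matrix whose entry at $x\neq 0$ is $\chi_i(x)\chi_{i+1}(x)D_i(\kappa(x))$ and whose entry at $0$ is $1$. Then
\[ \widetilde D_iJ_{\overline{\chi_{i+1}}}=J_{\chi_i}D_i. \]
Put $B=F_q\widetilde D_1F_q\cdots\widetilde D_{k-1}F_q$. Using Lemma~\ref{intertwine} and the last identity alternately, from right to left, we get $BJ_{\chi_k}=J_{\overline{\chi_1}}A'$. Hence $A'=J_{\overline{\chi_1}}^*BJ_{\chi_k}$ is a disjoint compression of a member of $W_k(F_q)$.
\end{proof}

It is well known that the diagonal and the circulant unitary matrices generate the unitary group. We include a proof of the version that we need.

\begin{lemma}\label{dense}
The union of the sets $W_{2^r}(E_m)$, $r\ge2$, is dense in the unitary group $U(m)$.
\end{lemma}

\begin{proof}
Since $E_m^4=I$, the sets $W_{4k}(E_m)$ increase with $k$, and their union is the one in the statement. This union is closed under multiplication. It contains every diagonal unitary matrix $D=E_m^4DE_m^4$ and every circulant unitary matrix $E_m^3DE_m$. Its closure therefore contains the closed subgroup generated by these two groups.

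Let $\mathfrak g$ be the complex span of the Lie algebra of this subgroup. Then $\mathfrak g$ contains the diagonal matrices and the circulant matrix $N$ all of whose entries are $1$. It is invariant under conjugation by $D_z=\operatorname{diag}(z)$ for $z$ in $\T^m$. For $j\ne k$ it thus contains
\[ \int_{\T^m}\overline{z_j}z_k\,D_zND_z^*\,dz, \]
which is the matrix unit in position $(j,k)$. So $\mathfrak g$ has dimension $m^2$. Since $U(m)$ is connected, the subgroup is all of $U(m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{compress}]
A contraction is a corner of a unitary matrix, and a corner is a disjoint compression. By Lemma~\ref{dense}, we may therefore assume that $U$ is in $W_{2^r}(E_m)$ with $m,r\ge2$.

By Dirichlet's theorem, Lemma~\ref{halve} can always be used with a set $Q$ of primes larger than $\ell$. As $F_q=E_q$ for such $q$, it can then be used again. After $r-1$ steps, transitivity gives
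\[ U\prec\bigcup_{n>\ell,\ n\text{ prime}}W_2(E_n). \]
For each such $n$ we apply the lemma once more, with $k=1$. Taking for $Q$ the primes congruent to $1$ modulo $n$ gives the first assertion. Taking $Q=\{\ell^{j(n-1)}:j\ge1\}$ gives the second.
\end{proof}

\section{Operators of Fourier type $2$}\label{factor}
For a finite matrix $A$ and an operator $T\colon X\to Y$, let $\|A\|_T$ be the norm of $A\otimes T$ from $\ell^2(X)$ to $\ell^2(Y)$. The factorization criterion of Lindenstrauss and Pe{\l}czy\'nski (see \cite[Chapter~2]{Pi}) states that
\begin{equation}\label{LP}
\gamma_2(T)=\sup\{\|U\|_T: U\text{ is a finite unitary matrix}\}.
\end{equation}

If $J$ is a disjoint isometry, then $J\otimes I_X$ is an isometry, and $J^*\otimes I_Y$ is a contraction by the Cauchy--Schwarz inequality. Moreover, $\|A\|_T$ is continuous in $A$. Consequently,
\[ A\prec\mathcal B\quad\Longrightarrow\quad\|A\|_T\le\sup_{B\in\mathcal B}\|B\|_T. \]
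The additive group of $\F_{\ell^k}$ is $\Z_\ell^k$, so $\|F_{\ell^k}\|_T=C_2(T,\Z_\ell^k)$. Theorem~\ref{compress} and \eqref{LP} now show that, for every prime $\ell$,
\begin{equation}\label{finite}
\gamma_2(T)\le\sup_{q\text{ prime}}C_2(T,\Z_q)\qquad\text{and}\qquad\gamma_2(T)\le\sup_{k\ge1}C_2(T,\Z_\ell^k).
\end{equation}

To reach arbitrary groups we use some standard transference facts; compare \cite{GKKT,HP,PW}.

\begin{lemma}\label{transfer}
Let $T\colon X\to Y$ be bounded and let $1<p\le2$.
\begin{enumerate}
\item[(a)] We have $C_p(T,\T)\le\liminf_{N\to\infty}C_p(T,\Z_N)$ and $C_p(T,\Z_N)\le\frac\pi2C_p(T,\T)$.
\item[(b)] If $K$ is a discrete or an open subgroup of $G$, then $C_2(T,K)\le C_2(T,G)$.
\item[(c)] We have $C_2(T^*,\widehat G)\le C_2(T,G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Give $\Z_N$ the normalized measure. A trigonometric polynomial of degree less than $N/2$ has the same Fourier coefficients as its restriction to the $N$th roots of unity, and the $L^p$ norms of these restrictions converge to its $L^p$ norm. By density, this gives the first inequality. For the second, extend a function on $\Z_N$ to a step function on $N$ equal arcs. The $L^p$ norm is unchanged, and for $|j|\le N/2$ the $j$th Fourier coefficient is multiplied by a scalar of modulus at least $2/\pi$.

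(b) If $K$ is discrete, choose a compactly supported unit vector $\phi$ in $L^2(G)$ whose translates by $K$ have disjoint supports. For a finitely supported $v\colon K\to X$, put $f=\sum_kv(k)\phi(\cdot-k)$. Then $f$ and $v$ have the same $L^2$ norm, and $\widehat f(\xi)=\widehat\phi(\xi)\widehat v(\xi|_K)$. The image of the measure $|\widehat\phi|^2d\xi$ under $\xi\mapsto\xi|_K$ has Fourier coefficients $\langle\phi(\cdot-k),\phi\rangle=\delta_0(k)$, so it is the normalized Haar measure of $\widehat K$. Hence $T\widehat f$ and $T\widehat v$ have the same $L^2$ norm.

If $K$ is open, let $f$ be the extension of $v$ by zero. Then $\widehat f(\xi)=\widehat v(\xi|_K)$. The restriction map has compact kernel and carries the Plancherel measure of $\widehat G$ to that of $\widehat K$, so the same conclusion holds.

(c) For test functions $f\colon G\to X$ and $h\colon\widehat G\to Y^*$, Fubini's theorem gives
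\[ \int_G\langle f,T^*\widehat h\rangle=\int_{\widehat G}\langle T\widehat f,h\rangle. \]
It remains to take the supremum over all $f$ of norm one in $L^2(G;X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Plancherel's theorem for functions with values in a Hilbert space gives $C_2(T,G)\le\gamma_2(T)$. Call $G$ \emph{good} if the reverse inequality holds for all $T$. By Lemma~\ref{transfer}(b), a group is good if it has a good subgroup that is discrete or open. By Lemma~\ref{transfer}(c) and the identity $\gamma_2(T^*)=\gamma_2(T)$, a group is good if its dual is good.

The circle contains every $\Z_q$, so it is good by \eqref{finite} and Lemma~\ref{transfer}(b). Hence $\Z$ is good.

Next let $G$ be infinite and discrete. If it has an element of infinite order, then it contains $\Z$. If it has elements of arbitrarily large finite order, then $C_2(T,\T)\le C_2(T,G)$ by parts (a) and (b) of the lemma. Otherwise $G$ has bounded exponent, so for some prime $\ell$ it contains $\Z_\ell^k$ for every $k$, and \eqref{finite} applies. Thus all infinite discrete groups are good. By duality, so are all infinite compact groups.

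By the structure theorem \cite[Theorem~2.4.1]{Ru}, a general $G$ has an open subgroup $\R^n\times K$ with $K$ compact. If $n\ge1$, then $G$ contains a discrete copy of $\Z$. If $n=0$ and $K$ is infinite, then $K$ is a good open subgroup. If $n=0$ and $K$ is finite, then $G$ is discrete. In each case $G$ is good.
\end{proof}

Applied to the identity operator, the theorem gives the exact constant in Kwapie\'n's theorem.

\begin{corollary}
For every infinite locally compact abelian group $G$, the Banach--Mazur distance from a nonzero space $X$ to a Hilbert space equals $C_2(X,G)$.
\end{corollary}

\section{Estimates for the Fourier transform on a product of two groups}\label{doubling}
From now on, $1<p<2$ is fixed. For a finite abelian group $G$, put
\[ S_Gf(\xi):=|G|^{-1/p'}\sum_{x\in G}f(x)\xi(x),\qquad \xi\in\widehat G. \]
The Hausdorff--Young inequality says that $\|S_Gf\|_{p'}\le\|f\|_p$, and $C_p(X,G)$ is the norm of $S_G$ from $\ell^p(G;X)$ to $\ell^{p'}(\widehat G;X)$. Note that $S_{G\times H}=S_G\otimes S_H$ and that the transpose of $S_G$ is $S_{\widehat G}$.

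We need two theorems about finite nonempty subsets of abelian groups; see \cite[Chapters~2 and~6]{TV}.
\begin{itemize}
\item \emph{The Balog--Szemer\'edi--Gowers theorem.} For each $a>0$ there is $b>0$ such that, if $x_1+x_2=x_3+x_4$ has at least $a|A|^3$ solutions in $A$, then some $B\subseteq A$ satisfies $|B|\ge b|A|$ and $|B+B|\le|B|/b$.
\item \emph{Pl\"unnecke's inequality.} If $|B+B|\le K|B|$, then the $k$-fold sumset of $B$ has at most $K^k|B|$ elements.
\end{itemize}
The following lemma is of a known kind; the same reasoning appears for $\R^d$ in the work of Christ \cite{Ch}.

\begin{lemma}\label{inverse}
For each $\varepsilon>0$ there is $c=c(p,\varepsilon)$ in $(0,1)$ with the following property. If $w$ is a function on a finite abelian group $\Gamma$ with $\|w\|_p\le1$ and $\|S_\Gamma w\|_{p'}\ge\varepsilon$, then the support of $w$ contains a set $B$ such that
\[ \|w1_B\|_p\ge c\qquad\text{and}\qquad|B+B|\le|B|/c. \]
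\end{lemma}

\begin{proof}
Write $\widehat w(\xi)=\sum_xw(x)\xi(x)$, and let $\nu$ be the normalized measure on $\widehat\Gamma$, so that $\|S_\Gamma w\|_{p'}=\|\widehat w\|_{L^{p'}(\nu)}$. For $j\ge0$, put $A_j=\{2^{-j-1}<|w|\le2^{-j}\}$ and $w_j=w1_{A_j}$.

We first single out one level. By real interpolation between $\ell^1\to L^\infty$ and $\ell^2\to L^2$, the Fourier transform maps the Lorentz space $\ell^{p,p'}$ to $L^{p'}(\nu)$, with a bound depending only on $p$. The Lorentz norm of $w$ is comparable to the $\ell^{p'}$ norm of the sequence on the left-hand side of
\[ 2^{-j}\big|\{|w|>2^{-j}\}\big|^{1/p}\le\sum_{i<j}2^{i+1-j}\|w_i\|_p. \]
Young's inequality therefore gives
\[ \|\widehat w\|_{L^{p'}(\nu)}\le C(p)\Big(\sum_j\|w_j\|_p^{p'}\Big)^{1/p'}. \]
Apply this to the sum of those $w_j$ for which $\|w_j\|_p<\delta$. The transform of that sum has norm at most $C(p)\delta^{1-p/p'}$, and we fix $\delta=\delta(p,\varepsilon)$ to make this at most $\varepsilon/2$. There are at most $\delta^{-p}$ other indices. For one of them,
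\[ \|w_j\|_p\ge\|\widehat{w_j}\|_{L^{p'}(\nu)}\ge\varepsilon_1:=\varepsilon\delta^p/2. \]

Put $A=A_j$ and $t=2^j|\widehat{w_j}|/|A|$, so that $0\le t\le1$. Since $\|w_j\|_p\le1$, we have $2^j\ge|A|^{1/p}/2$. Together with Parseval's identity, this gives
\[ \int t^{p'}d\nu\ge\frac{(\varepsilon_1/2)^{p'}}{|A|}\qquad\text{and}\qquad\int t^2\,d\nu\le\frac1{|A|}. \]
For $0<\lambda<1$ we have $t^{p'}\le\lambda^{p'-2}t^2+\lambda^{-2}t^4$. As $p'>2$, we may choose $\lambda$ so small that $\int t^4d\nu\ge a/|A|$ follows, with $a=a(p,\varepsilon)>0$.

Since $|2^jw_j|\le1_A$, the number of solutions of $x_1+x_2=x_3+x_4$ in $A$ is at least $|A|^4\int t^4d\nu\ge a|A|^3$. Let $B$ and $b$ be given by the Balog--Szemer\'edi--Gowers theorem. The values of $|w|$ on $A$ differ by at most a factor $2$, so $\|w1_B\|_p\ge b^{1/p}\varepsilon_1/2$.
\end{proof}

Say that two finite abelian groups are \emph{$L$-separated} if there is a prime $\ell\le L$ such that multiplication by $\ell$ annihilates one of them and has a kernel of at most $\ell$ elements on the other. The dual groups are then also $L$-separated. For a function $y$ on a finite set and an integer $n\geq1$, define the norm
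\[ \|y\|_{(n)}:=\max_{|\Sigma|\le n}\|y1_\Sigma\|_{p'}. \]

\begin{lemma}\label{key}
Given $L\ge2$ and $\varepsilon>0$, there is a positive integer $M=M(p,L,\varepsilon)$ with the following property. Let $G$ and $H$ be $L$-separated, let $f$ be a function on $G\times H$, and put $u=(I\otimes S_H)f$ and $v=(S_G\otimes S_H)f$. Then, for every $n\ge1$,
\begin{equation}\label{keyineq}
\Big(\sum_{\alpha\in\widehat G}\|v(\alpha,\cdot)\|_{(n)}^{p'}\Big)^{1/p'}\le\varepsilon\|f\|_p+\Big(\sum_{g\in G}\|u(g,\cdot)\|_{(Mn)}^p\Big)^{1/p}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\Gamma=\widehat G\times\widehat H$. By duality, the left-hand side of \eqref{keyineq} equals $\sum_\Gamma vw$ for some $w$ with $\|w\|_p\le1$ such that each $w(\alpha,\cdot)$ is supported on at most $n$ points.

As long as the transform of what remains of $w$ has norm larger than $\varepsilon$, we apply Lemma~\ref{inverse} and delete the resulting set $B$ from the support. Each step lowers the $p$th power of the norm by at least $c^p$, so there are at most $c^{-p}$ steps. We obtain $w=w'+w''$, where $w'$ is the restriction of $w$ to the union of the deleted sets and $\|S_\Gamma w''\|_{p'}\le\varepsilon$. By transposition,
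\begin{equation}\label{error}
\Big|\sum_\Gamma vw''\Big|=\Big|\sum_{G\times H}f\,S_\Gamma w''\Big|\le\varepsilon\|f\|_p.
\end{equation}

Let $B$ be one of the deleted sets, and let $B_1$ and $B_2$ be its projections on $\widehat G$ and $\widehat H$. Put $\ell\cdot B=\{\ell x:x\in B\}$. If $\ell$ annihilates $\widehat H$, then $\ell\cdot B$ lies in $\widehat G\times\{0\}$ and has at least $|B_1|/\ell$ elements. The set $B+\ell\cdot B$ contains a translate of it in each layer $\widehat G\times\{\beta\}$ with $\beta$ in $B_2$. By Pl\"unnecke's inequality,
\[ |B_1||B_2|\le\ell\,|B+\ell\cdot B|\le Lc^{-L-1}|B|. \]
By symmetry, the same holds if $\ell$ annihilates $\widehat G$. Since $B$ lies in the support of $w$, we also have $|B|\le n|B_1|$, and hence $|B_2|\le Lc^{-L-1}n$.

Fix an integer $M\ge Lc^{-L-1-p}$. We have shown that $w'$ is supported in $\widehat G\times\Sigma$ for a single set $\Sigma$ with $|\Sigma|\le Mn$. The inequalities of H\"older, Hausdorff--Young, and Minkowski now give
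\begin{align*}
\Big|\sum_\Gamma vw'\Big|&\le\Big(\sum_{\beta\in\Sigma}\|v(\cdot,\beta)\|_{p'}^{p'}\Big)^{1/p'}
\le\Big(\sum_{\beta\in\Sigma}\|u(\cdot,\beta)\|_{p}^{p'}\Big)^{1/p'}\\
&\le\Big(\sum_{g\in G}\|u(g,\cdot)1_\Sigma\|_{p'}^p\Big)^{1/p}\le\Big(\sum_{g\in G}\|u(g,\cdot)\|_{(Mn)}^p\Big)^{1/p}.
\end{align*}
Adding \eqref{error}, we obtain \eqref{keyineq}.
\end{proof}

\begin{remark}
The separation cannot be dropped. When $G=H$, the diagonal of $\Gamma$ is a subgroup which meets each fiber in one point and yet projects onto all of $\widehat H$. The next section exploits this difference.
\end{remark}

\section{Dependence on the group when $p\neq2$}\label{failure}
We build a norm from a chain of the norms $\|\cdot\|_{(n)}$, in such a way that Lemma~\ref{key} controls each term by its neighbor.

\begin{lemma}\label{space}
Let $L\ge2$ be an integer. For every finite abelian group $H$ of sufficiently large order, there is a finite-dimensional space $X$ such that $C_p(X,H)\ge2^{L-1}$, while $C_p(X,G)\le6$ whenever $G$ and $H$ are $L$-separated.
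\end{lemma}

\begin{proof}
Let $M=M(p,L,2^{-L})$. For $x$ in $\C^H$, put
\[ N_{-1}(x)=\|x\|_p\qquad\text{and}\qquad N_j(x)=2^j\|S_Hx\|_{(M^{L-j})},\quad 0\le j\le L. \]
Let $X$ be $\C^H$ with the norm $\|x\|_X=\big(\sum_{j=-1}^LN_j(x)^2\big)^{1/2}$.

Suppose that $G$ and $H$ are $L$-separated. For $f\colon G\to X$, set
\[ a_j=\Big(\sum_{g\in G}N_j(f(g))^p\Big)^{1/p}\qquad\text{and}\qquad b_j=\Big(\sum_{\alpha\in\widehat G}N_j(S_Gf(\alpha))^{p'}\Big)^{1/p'}. \]
The inequalities of Minkowski and Hausdorff--Young give $b_{-1}\le a_{-1}$. Since $N_0\le N_{-1}$, we also have $b_0\le a_{-1}$. Lemma~\ref{key} with $n=M^{L-j}$ shows that
\[ b_j\le2^{j-L}a_{-1}+2a_{j-1},\qquad1\le j\le L. \]
Because $p\le2\le p'$, we may use Minkowski's inequality at both ends to get
\[ \|S_Gf\|_{\ell^{p'}(X)}\le\Big(\sum_jb_j^2\Big)^{1/2}\le4a_{-1}+2\Big(\sum_ja_j^2\Big)^{1/2}\le6\|f\|_{\ell^p(X)}. \]

For the lower bound, define $f\colon H\to X$ by $f(h)=\delta_h$. The function $S_H\delta_h$ has constant modulus $|H|^{-1/p'}$, so $N_j(\delta_h)\le2^L(M^L/|H|)^{1/p'}$ for $j\ge0$. Since $M$ does not depend on $H$, we have $\|\delta_h\|_X\le2$ when $|H|$ is large, and then $\|f\|_{\ell^p(X)}\le2|H|^{1/p}$.

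On the other hand, the value of the transform of $f$ at a character $\beta$ is the vector $|H|^{-1/p'}\beta$ in $X$. The scalar function $\beta$ satisfies $S_H\beta=|H|^{1/p}\delta_{\overline\beta}$, so
\[ \|\beta\|_X\ge N_L(\beta)=2^L|H|^{1/p}. \]
Summing over $\beta$, we see that the transform of $f$ has norm at least $2^L|H|^{1/p}$ in $\ell^{p'}(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{indep}]
If $\mathcal S=\mathcal G$, we take a Hilbert space, so assume otherwise. Let $\mathcal F(\T)$ be the family of finite cyclic groups, and let $\mathcal F(\Z_\ell^\infty)=\{\Z_\ell^k:k\ge1\}$. A space $X$ has Fourier type $p$ with respect to $K$ in $\mathcal G$ if and only if
\begin{equation}\label{local}
\sup_{G\in\mathcal F(K)}C_p(X,G)<\infty.
\end{equation}
For $K=\T$ this is Lemma~\ref{transfer}(a). For $K=\Z_\ell^\infty$ it holds because the functions of finitely many coordinates are dense.

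For $K$ in $\mathcal G$ and $L\ge2$, let $X_{K,L}$ be the space of Lemma~\ref{space} for some sufficiently large $H$ in $\mathcal F(K)$. Let $X$ be the $\ell^2$ sum of the spaces $X_{K,L}$ with $K\notin\mathcal S$, where we keep only $L\ge\ell$ when $K=\Z_\ell^\infty$. Then $X$ is separable and reflexive. By Minkowski's inequality, $C_p(X,G)$ is the supremum of the corresponding constants of the summands. In particular, \eqref{local} fails for every $K\notin\mathcal S$.

Now let $K'$ be in $\mathcal S$ and $G$ in $\mathcal F(K')$, and consider a summand $X_{K,L}$ built on the group $H$. If $K=\Z_\ell^\infty$, then $\ell\le L$ annihilates $H$. Its kernel on $G$ has at most $\ell$ elements, since $G$ is cyclic or has order prime to $\ell$. Thus $C_p(X_{K,L},G)\le6$. If $K=\T$, then $H$ is cyclic and $K'=\Z_{\ell'}^\infty$ for some prime $\ell'$, so the same bound holds when $L\ge\ell'$. This leaves finitely many summands, independent of $G$. Each is finite-dimensional, so its constants are bounded over all groups by the scalar Hausdorff--Young inequality. Hence \eqref{local} holds for $K'$.
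\end{proof}

\section{The optimal exponent}\label{exponent}
Theorem~\ref{compress} places the Walsh matrices, approximately, inside the cyclic Fourier matrices, and conversely. This does not conflict with Theorem~\ref{indep}. The columns of $J_\chi$ are spread over about $q/m$ points. That costs nothing in $\ell^2$, but in the Hausdorff--Young inequality it loses a factor of order $(q/m)^{1/p-1/2}$. Lemma~\ref{inverse} shows that such a loss can be avoided only by functions that put a fixed part of their mass on a set with small doubling, and these sets detect the torsion of the group.

Our examples separate the groups at one prescribed exponent. Bourgain's theorems, quoted in the introduction, show that the existence of some nontrivial exponent does not distinguish $\T$ from $\Z_2^\infty$. We have not decided the question that lies between these two results.

\begin{question}
Does a Banach space of Fourier type $p$ have Walsh type $r$ for every $1<r<p$, and conversely?
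\end{question}

\end{document}
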